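\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\dist}{distor}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\cross}{cr}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Knot distortion via Gauss diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the distortion of a knot is determined, up to a polynomial, by a combinatorial invariant of its diagrams. Let $\iota(K)$ be the least $k$ such that $K$ has a Gauss diagram in which no chord crosses more than $k$ others. We prove that $\iota(K)^{1/C}\leq \dist(K)\leq \iota(K)^C$ for every nontrivial knot, with $C$ universal. This characterizes the families of knots with bounded distortion.

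We also prove that the distortion of any connected sum is polynomially equivalent to the largest distortion of a summand, that the distortion of a cable or Whitehead double is at least a fixed power of the crossing number of its companion, and that restricting to polygons changes distortion at most polynomially.
\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gro83} proposed to measure the complexity of a knot by how close in space it must bring points that are far apart along it.

\begin{definition}
For a rectifiable simple closed curve $\gamma\subset\R^3$ with arclength distance $d_\gamma$, let
$$\dist(\gamma)=\sup_{x\neq y}\frac{d_\gamma(x,y)}{|x-y|}.$$
For a tame knot $K$, let $\dist(K)$ be the infimum of $\dist(\gamma)$ over rectifiable representatives, and let $\dist_{PL}(K)$ be the infimum over polygonal ones.
\end{definition}

Pardon \cite{Par11} showed that there are knots of arbitrarily large distortion. On the other hand, any number of trefoils can be tied along a circle with bounded distortion, so crossing number, genus and bridge number give no unbounded lower bound. Vasudevan \cite[Question 1.2]{Vas25} asks how the distortion of a general knot can be estimated. We take up the two-sided form of this problem.

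\begin{question}\label{question}
Is there a combinatorial invariant that bounds $\dist(K)$ from above and below for every knot? In particular, which families of knots have bounded distortion?
\end{question}

The answer involves only the order in which a knot passes through its crossings.

\begin{definition}
Two crossings $a,b$ of a knot diagram are \emph{interlaced} if the knot meets them in the cyclic order $a,b,a,b$; that is, if their chords in the Gauss diagram intersect. The \emph{interlacement number} $\iota(K)$ is the least $k$ such that $K$ has a diagram in which each crossing is interlaced with at most $k$ others.
\end{definition}

\begin{theorem}\label{main}
There is a universal constant $C$ such that every nontrivial tame knot $K$ satisfies
$$\iota(K)^{1/C}\leq \dist(K)\leq \dist_{PL}(K)\leq \iota(K)^C.$$
\end{theorem}

Thus a family of knots has bounded distortion if and only if it has diagrams in which each crossing is interlaced with boundedly many others. Pardon points out in \cite{Par11} that it is not known whether $\dist=\dist_{PL}$. Theorem \ref{main} shows that they agree up to a polynomial.

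Our second result concerns satellites. Let $V\subset S^3$ be a solid torus whose core is a nontrivial knot $J$. We call a knot $K$ in the interior of $V$ a \emph{nondegenerate satellite} of $J$ if it meets every properly embedded planar surface in $V$ whose class in $H_2(V,\partial V)$ is nonzero. This is automatic when the winding number of $K$ in $V$ is nonzero, as it is for connected sums and cables. It also holds for Whitehead doubles (Lemma \ref{whitehead}). We write $\cross(J)$ for the crossing number.

\begin{theorem}\label{satellites}
There is a universal constant $C$ such that every nondegenerate satellite $K$ of $J$ satisfies
$$\dist(K)\geq \dist(J)^{1/C}.$$
If the winding number is not $\pm1$, then moreover
$$\dist(K)\geq \cross(J)^{1/C}.$$
\end{theorem}

\begin{cor}\label{sums}
There is a universal constant $C$ such that, for any nontrivial knots $K_1,\dots,K_n$,
$$\max_i\dist(K_i)^{1/C}\leq \dist(K_1\#\cdots\#K_n)\leq \max_i\dist(K_i)^{C}.$$
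\end{cor}

The untwisted Whitehead double and the $(2,1)$-cable of $J$ have diagrams with $O(\cross(J))$ crossings. So their distortion is polynomially equivalent to $\cross(J)$.

We now compare these results with earlier lower bounds. Pardon \cite{Par11} proved $\dist(T_{p,q})\gtrsim\min\{p,q\}$, and bounded the distortion of a cable in terms of its winding number. Gromov and Guth \cite{GG12} obtained bounds from hyperbolic branched covers. Blair, Campisi, Taylor and Tomova \cite{BCTT20} gave a bound in terms of the minimum of bridge number and bridge distance. Vasudevan \cite{Vas25} proved $\dist(T_{p,p+1}\#K)\gtrsim p$ for every $K$; Corollary \ref{sums} has a worse exponent, but allows arbitrary summands. The only geometric input of these proofs is a bound on the conformal length $\sup_{x,r}\length(\gamma\cap B(x,r))/r$. Stretching a plat makes the conformal length at most a constant times the bridge number, so none of them can show that a family of bounded bridge number has unbounded distortion. By Theorem \ref{satellites}, distortion tends to infinity along the untwisted Whitehead doubles of any sequence of distinct two-bridge knots. These have bridge number four, genus one and trivial Alexander polynomial. For other results on distortion, see \cite{DS09} and \cite{Stu16}.

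We have not tried to optimize $C$. We also do not know an algorithm that computes $\iota(K)$, or whether reduced alternating diagrams realize it up to a polynomial.

\subsection{Ideas in the proofs}

A curve of small distortion has a second property besides small conformal length: all its strands in a ball belong to a single strand of a somewhat larger ball. This property is isolated in \cite{Vas25} under the name diametrical distortion. It says that at most two arcs of the curve cross a thick spherical shell. Two interlaced crossings are joined by four arcs, so they cannot lie on opposite sides of such a shell. This is the reason for Theorem \ref{main}.

To pass from a polygon to a diagram, we cut space into boxes as in \cite{Par11} and \cite{GG12}, and assemble a diagram box by box. (Related decompositions are compared with the treewidth of diagrams in \cite{dMPSS19} and \cite{LdM23}.) The difficulty is that a point where the curve is cut stays on the boundary of a box at every smaller scale. We arrange that it takes part in crossings at only a few of these scales.

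In the other direction, we sort the crossings by distance from a base point. Such layerings of chord diagrams were used by Gy\'arf\'as \cite{Gya85}. Here they give nested disks in the plane, which we draw at geometrically decreasing scales.

For satellites, we follow Schubert \cite{Sch54} in intersecting the companion torus with a family of spheres, and Lackenby \cite{Lac09,Lac14} in making it normal, so that most of the companion exterior is an interval bundle. Bounding the total number of crossings is not enough for us, so we rebuild a diagram of the companion one slice at a time. Polynomial crossing bounds from sweepouts by spheres also appear in work of King \cite{Kin03} on shellable triangulations. The satellite argument is needed for Theorem \ref{main} itself, because a polygon close to a rectifiable curve is only known to be a satellite of it.

\subsection{Structure of the paper}

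Section \ref{to diagrams} turns polygons into diagrams, and Section \ref{to curves} turns diagrams into polygons. Section \ref{companions} produces a diagram of a companion from a diagram of its satellite. Section \ref{proofs} deduces the main theorems.

All implied constants are universal. For $k\geq2$, the notation $k^{O(1)}$ stands for a quantity bounded by a universal power of $k$. Topological constructions are piecewise linear.

\section{From polygons to diagrams}\label{to diagrams}

In this section, we prove the following.

\begin{prop}\label{polygon to diagram}
If $K$ is represented by a polygon $\gamma$ with $\dist(\gamma)\leq D$, where $D\geq2$, then $\iota(K)\leq D^{O(1)}$.
\end{prop}

\subsection{Boxes and walls}

Choose coordinates so that each coordinate function is injective on the vertices of $\gamma$. A \emph{box} $Q$ is a product of three closed intervals, and its \emph{size} $|Q|$ is the length of its longest side. Two points of $\gamma\cap Q$ are within arclength $2D|Q|$ of each other, so $\length(\gamma\cap Q)\leq4D|Q|$.

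Start with a cube containing $\gamma$ in its interior. At each step, take a largest box $Q$ of the current partition and cut it in two along a \emph{wall} $W$, which is perpendicular to a longest side and meets that side in its middle third. Put $|W|=|Q|$. Stop when each box meets $\gamma$ only within two adjacent edges. The sides of any one box differ by a factor of at most $3$, and so do the sizes of the boxes in any one partition. The points of $\gamma$ on walls are called \emph{punctures}.

\begin{lemma}\label{walls}
Let $m=cD$, where $c$ is a large universal constant. The walls can be chosen to miss the vertices of $\gamma$ and to satisfy the following.
\begin{enumerate}
\item Each wall contains at most $m$ punctures.
\item Punctures on distinct walls $W,W'$ are at least $m^{-2}\min\{|W|,|W'|\}$ apart.
\item Suppose $W$ cuts $Q$. Let $a>0$, and let $\alpha:[-3m^2a,3m^2a]\to\gamma\cap Q$ be a unit speed arc with $\alpha(0)\in W$. Then the points $\alpha(t)$ with $|t|\geq a$ do not all lie strictly on one side of $W$.
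\end{enumerate}
\end{lemma}

\begin{proof}
We choose the walls in order. Scale the box being cut so that $|Q|=1$, and look for a wall $\{h=z\}$, where $h$ is the relevant coordinate. We exclude three small sets of values of $z$.

By the Hardy--Littlewood maximal inequality, outside a set of measure $O(D/m)$ we have
\begin{equation}\label{maximal}
\length(\gamma\cap Q\cap\{|h-z|\leq u\})\leq mu\qquad\text{for all }u>0.
\end{equation}
Letting $u\to0$ gives (1).

The earlier punctures within distance $1$ of $Q$ lie on the boundaries of $O(1)$ boxes of the current partition, so there are $O(m)$ of them. Excluding a set of measure $O(1/m)$ keeps the new wall $m^{-2}$ away from them. This gives (2).

For a local maximum $p$ of $h$ on $\gamma$ lying in $Q$, let $d(p)$ be the supremum of those $d\geq 0$ for which some arc of $\gamma\cap Q$ through $p$ has $h\leq h(p)$ throughout and $h\leq h(p)-d$ at both ends. If $h(p)-d(p)<y<h(p)$, then $p$ is the unique highest point of its component of $\gamma\cap\{h>y\}$, and this component is an arc in $Q$. Hence
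$$\sum_p d(p)\leq\int\#(\gamma\cap Q\cap\{h=y\})\,dy\leq4D.$$
Exclude all $z$ with $|z-h(p)|\leq d(p)/m$ for some $p$, and do the same for local minima. This removes measure $O(D/m)$. For large $c$, a set of positive measure remains in the middle third.

Suppose (3) fails, say with $h(\alpha(t))<z$ for $|t|\geq a$. The highest point $p$ of $\alpha$ satisfies $0\leq h(p)-z\leq a$. Each of the two end portions of $\alpha$ has length greater than $m^2a$, so by \eqref{maximal} it contains a point with $h<z-ma$. Thus $d(p)\geq ma$, and $z$ was excluded.
\end{proof}

\subsection{Assembling a diagram}

The \emph{punctures of} a box $Q$ are those on $\partial Q$, together with those on the wall that cuts $Q$, if there is one. There are at most $7m$ of them, and their walls have size at least $|Q|$. Call a face of $Q$ \emph{old} if it lies in a wall of size greater than $2m^2|Q|$. By Lemma \ref{walls}(2), at most one old face contains punctures.

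\begin{definition}
If $Q$ is cut and the punctures on its old face all lie in the same half, these punctures are \emph{dormant} at $Q$. All other punctures of $Q$ are \emph{active} at $Q$.
\end{definition}

A puncture $x\in W$ is active at only $O(m)$ boxes. Indeed, the boxes with $x$ on their boundary form two nested chains. In each chain the face containing $x$ is old after $O(\log m)$ steps. From then on, whenever $x$ is active at a box that is cut, the next box contains fewer punctures of $W$.

\begin{lemma}\label{assembly}
There is a diagram of $K$, and a weakly monotone degree one map $\mu$ from its parametrizing circle to $\gamma$, with the following property. The crossings can be assigned to boxes, $O(m^2)$ to each box, so that $\mu$ sends both preimages of a crossing assigned to $Q$ to punctures active at $Q$.
\end{lemma}

\begin{proof}
Let $\tau_Q$ be the union of $\gamma\cap Q$ with the outward normal rays from the points of $\gamma\cap\partial Q$. Fix a generic linear projection. We prove the corresponding statement for each $\tau_Q$, working up from the uncut boxes. The diagram will be the projection of a tangle obtained from $\tau_Q$ by a compactly supported isotopy, and far out on each ray $\mu$ will be constant, equal to the puncture of that ray. For the initial cube this gives the lemma.

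If $Q$ is not cut, then $\tau_Q$ consists of $O(1)$ segments and rays. We choose $\mu$ to send all the crossing points on each strand to one of its end punctures.

Now let $Q=Q_1\cup Q_2$, with the dormant punctures, if any, in $Q_1$. Let $e$ be the unit normal of the wall pointing into $Q_2$. Translate $\gamma\cap Q_2$ by $Le$, and join the two copies of each puncture of the wall by a segment. If a ray leaves $x\in\partial Q_2$ in a direction $u\perp e$, replace it by the polygonal path through
$$x+Le,\qquad x+Le+Lu,\qquad x+2Lu,$$
followed by the rest of the ray. The paths with a given $u$ are disjoint translates of one another, and they stay on the same side of the plane of the wall as $Q_2$. So increasing $L$ from $0$ is an isotopy of $\tau_Q$.

For large $L$, the result agrees with $\tau_{Q_1}$ and a translate of $\tau_{Q_2}$ over two large disks $\Delta_1,\Delta_2$ in the projection plane. There we substitute the diagrams given by induction. Outside these disks there are $O(m)$ segments and rays, each belonging to a puncture of $Q$. We extend $\mu$ accordingly, and assign their $O(m^2)$ crossings to $Q$.

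It remains to clear the dormant rays of crossings. They form a ribbon of parallel rays leaving $\Delta_1$, and no path from $Q_2$ merges with this ribbon. After rescaling by $1/L$, the picture converges to a fixed spatial graph with generic projection. So for large $L$, each strand that meets the ribbon passes entirely over it or entirely under it. An overpass or underpass can be rerouted along any path. We reroute each one down one side of the ribbon, around $\Delta_1$, and back up the other side. There are $O(m)$ of them, and each acquires $O(m)$ crossings, all with strands of active punctures.
\end{proof}

\subsection{Proof of Proposition \ref{polygon to diagram}}

We use the diagram of Lemma \ref{assembly}. Call the two punctures associated to a crossing its \emph{ends}, and the size of its box its \emph{size}. Each puncture is an end of $O(m^3)$ crossings. By Lemma \ref{walls}(1) and (2), a ball of radius $4Dr$ contains $m^{O(1)}$ punctures on walls of size at least $r$. Therefore
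\begin{equation}\label{count}
\text{only $m^{O(1)}$ crossings of size at least $r$ have an end in a given ball of radius $4Dr$.}
\end{equation}

Fix a crossing of size $r$ with ends $x,y$. Consider an interlaced crossing of size $s$ with ends $x',y'$. We may ignore the $O(m^4)$ crossings with an end on the wall of $x$ or the wall of $y$. Since $\mu$ is monotone, the points $x,x',y,y'$ are then distinct and alternate on $\gamma$. If $s\geq r$, one of $x',y'$ lies on the shorter arc from $x$ to $y$. This arc has length at most $2Dr$, so \eqref{count} applies.

Suppose $s<r$. The shorter arc $I$ from $x'$ to $y'$ has length at most $2Ds$ and contains one of $x,y$, say $x$. By \eqref{count}, each dyadic range of $s$ contributes $m^{O(1)}$ crossings. So it suffices to bound the number of ranges. Let $W$ be the wall of $x$, and put $a=s/(3m^4)$. Since $s<r\leq|W|$, after omitting $O(m\log m)$ ranges we may assume that $2Ds<|W|/m^2$, and that no puncture of $W$ has arclength distance from $x$ in $[a,2Ds]$.

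By Lemma \ref{walls}(2), $I$ then lies in the interior of the box cut by $W$. The box of the second crossing is smaller and contains $x'$ and $y'$, so it lies in one of the two halves. Hence $x'$ and $y'$ lie strictly on the same side of $W$. By Lemma \ref{walls}(2) again, both are at least $s/m^2=3m^2a$ away from $x$. Finally, $I$ meets $W$ only at arclength less than $a$ from $x$. This contradicts Lemma \ref{walls}(3), so no other range occurs. \qed

\section{From diagrams to polygons}\label{to curves}

In this section, we fix a plane diagram in which each crossing is interlaced with at most $k$ others, where $k\geq2$. We decompose it along nested disks, and then draw it with distortion $k^{O(1)}$.

\subsection{Depth}

Choose a point $o$ of the parametrizing circle whose image borders the unbounded face and is not a crossing. Let $H$ be the graph whose vertices are $o$ and the preimages of the crossings. Two vertices are adjacent if they are consecutive on the circle, belong to the same crossing, or belong to interlaced crossings. All degrees are at most $2k+3$.

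The \emph{depth} of a vertex is its distance from $o$ in $H$. For $j\geq1$, a \emph{$j$-run} is a maximal sequence of consecutive vertices of depth at least $j$. We regard it as a closed arc of the circle.

\begin{lemma}\label{runs}
\leavevmode
\begin{enumerate}
\item For $j\geq2$, two adjacent vertices of depth at least $j$ lie in the same $(j-1)$-run.
\item A $j$-run contains $k^{O(1)}$ vertices of depth at most $j+5$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path in $H$ can be drawn in the closed disk along the circle and the chords of its vertices. Consequently, if $x,x',y,y'$ occur in this cyclic order, possibly with coincidences, then every path from $x$ to $y$ comes within distance $1$ of every path from $x'$ to $y'$.

For (1), let $x,y$ be the adjacent vertices, and let $z$ lie on the arc between them that misses $o$. A geodesic from $z$ to $o$ comes within distance $1$ of $x$ or $y$. So $z$ has depth at least $j-1$.

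For (2), let $a,b$ be the vertices just outside the two ends of the run. They have depth $j-1$. Let $z$ be a vertex of the run with depth at most $j+5$. A geodesic from $z$ to $o$ leaves the run within six steps, along an edge $xy$ whose ends have depth at least $j-1$. Exchanging $a$ and $b$ if necessary, the points $x,a,y,o$ are in cyclic order. So a geodesic from $a$ to $o$ has a vertex within distance $1$ of $x$ or $y$. This vertex has depth at least $j-2$, and hence is within distance $1$ of $a$. Thus $z$ is within distance $8$ of $a$.
\end{proof}

\subsection{Nested disks}

A \emph{strand} of a disk in the plane is a component of its preimage in the parametrizing circle.

\begin{prop}\label{disks}
There is a finite rooted tree of closed disks in the plane with the following properties. The root contains the diagram in its interior. The boundary of each other disk meets the diagram, transversely and away from the crossings. The children of a disk are disjoint and lie in its interior. Calling a disk minus the interiors of its children a \emph{piece}, we have:
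\begin{enumerate}
\item Each piece contains at most $N=k^{O(1)}$ crossings, and its boundary meets the diagram in at most $N$ points.
\item If $\Delta'$ is a child of a disk $\Delta$ other than the root, then only one strand of $\Delta$ meets $\Delta'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $j=3i$ with $i\geq1$, and let $X$ be a component of the union of the images of the $j$-runs. By Lemma \ref{runs}(1), two $j$-runs whose images meet lie in one $(j-1)$-run. So all the runs forming $X$ lie in one $(j-1)$-run. Any other point of the preimage of $X$ is a vertex adjacent to one of these runs. Applying Lemma \ref{runs}(1) again, the whole preimage of $X$ lies in one $(j-2)$-run $I$.

Let $\widehat X$ be the union of $X$ with its bounded complementary regions. The complement of $I$ is an arc through $o$ whose image misses $X$, so this image misses $\widehat X$. Hence the preimage of $\widehat X$ also lies in $I$.

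The disks of generation $i$ are thin regular neighborhoods of the maximal sets $\widehat X$, taken thinner as $i$ increases. Each lies in the interior of a disk of generation $i-1$, where generation $0$ is the root. If $i\geq2$, a small neighborhood of $I$ lies in a $(j-3)$-run, whose image lies in the parent disk. This proves (2).

The crossings in the piece associated to $X$ come from vertices of $I$ of depth less than $j+3$. Wherever the diagram leaves this disk or one of its children, it does so next to a vertex of $I$, along an edge that lies in no $(j+3)$-run. That vertex has depth at most $j+3$. So (1) follows from Lemma \ref{runs}(2) applied to $I$. For the root piece, only vertices of depth at most $3$ are involved.
\end{proof}

\subsection{Drawing the pieces}

We use the theorem of de Fraysseix, Pach and Pollack \cite{dFPP90}: a plane triangulation with $n$ vertices has an equivalent straight line drawing with its vertices on an $O(n)\times O(n)$ integer grid.

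\begin{prop}\label{diagram to polygon}
The knot of the diagram has a polygonal representative of distortion $k^{O(1)}$.
\end{prop}

\begin{proof}
For each disk $\Delta$, collapse each of its children to a vertex, and, unless $\Delta$ is the root, collapse its exterior in $S^2$ to a vertex. The diagram becomes a connected graph on $S^2$ with $O(N)$ edges. Extend a subdivision of it to a triangulation with $O(N)$ vertices, and draw this on a grid with the exterior vertex on the outer triangle. Rescale the drawing to fit in $\{|z|\leq1/8\}$, with the centroid of the outer triangle at $0$. All angles, and all distances between disjoint edges, are at least $N^{-O(1)}$.

For $\Delta$ other than the root, truncate the outer triangle near the exterior vertex, and continue the severed edges radially to $|z|=1/4$. In the annulus $1/4\leq|z|\leq1/2$, interpolate their arguments linearly to the directions of the corresponding edges at the vertex $\Delta$ in the drawing for its parent. This preserves the angular separation $N^{-O(1)}$. Replace the resulting spirals by fine inscribed polygons, and continue radially to $|z|=1$. Finally, in every drawing, raise the overstrand at each crossing.

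We obtain spatial graphs $\Gamma_\Delta$ and a number $R=N^{O(1)}$, with $R\geq4N$, such that the following hold. Each $\Gamma_\Delta$ has length at most $R$. Two of its points at distance $t\leq1/R$ are joined in it by a path of length at most $Rt$. The child vertices are at least $1/R$ apart, and within $1/R$ of each of them $\Gamma_\Delta$ is a planar star of straight segments.

Put $\epsilon=R^{-2}$. Starting from the root, replace the $\epsilon$-neighborhood of each child vertex by the graph of that child, scaled by $\epsilon$ relative to its parent. The result is a polygon $\gamma$ with the given diagram on $S^2$. Its length over a disk of the tree with radius $r$ is at most $Rr\sum_j(N\epsilon)^j\leq2Rr$.

Let $x,y\in\gamma$. Let $\Delta$ be the smallest disk containing both projections, and rescale it to have radius $1$. By Proposition \ref{disks}(2), $d_\gamma(x,y)\leq2R/\epsilon$. This is enough if $|x-y|\geq\epsilon^2$. Otherwise $x$ and $y$ do not lie over distinct children, so one of them, say $x$, lies over no child. The curve $\gamma$ agrees with $\Gamma_\Delta$ over the complement in $\Delta$ of the $\epsilon/2$-neighborhoods of the child vertices. So $y\in\Gamma_\Delta$, and there is a path in $\Gamma_\Delta$ from $x$ to $y$ of length at most $R|x-y|<\epsilon/2$. This path lies in $\gamma$. Hence $\dist(\gamma)\leq2R\epsilon^{-3}$.
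\end{proof}

\section{Diagrams of companion knots}\label{companions}

In this section, we prove the diagrammatic form of Theorem \ref{satellites}.

\begin{prop}\label{companion}
Let $K$ be a nondegenerate satellite of $J$ with winding number $w$, and suppose $\iota(K)\leq k$, where $k\geq2$. Then $\iota(J)\leq k^{O(1)}$. If $|w|\neq1$, then $\cross(J)\leq k^{O(1)}$.
\end{prop}

Let $V$ be the companion solid torus, let $T=\partial V$, and let $Y$ be the closure of $S^3-V$. Since $J$ is knotted and $K$ meets every meridian disk, $T$ is incompressible in $S^3-K$. Throughout the section, \emph{few} means at most $k^{O(1)}$.

\subsection{A sweepout by spheres}

Given two disjoint spheres transverse to $K$, an \emph{arc across} the region between them is a component of the intersection of $K$ with that region having one end on each sphere.

\begin{lemma}\label{sweepout}
There are a triangulation $\mathcal T$ of $S^3$ with $K$ in its $1$-skeleton, and a function $h$ that is linear on simplices and injective on vertices, with the following properties.
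\begin{enumerate}
\item Every level of $h$ that misses the vertices is a union of spheres.
\item Certain of these levels cut $S^3$ into connected regions, called \emph{chambers}, each of which meets few tetrahedra and has few boundary spheres.
\item If two boundary spheres of chambers are separated by a third, then there are at most two arcs across the region between them.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the disks of Proposition \ref{disks}. Triangulate the root disk so that the diagram and all the disks are subcomplexes, with few triangles in each piece, and subdivide barycentrically twice. We thicken each disk $\Delta$ to a ball $B_\Delta$, adding one vertex at a time and treating deeper generations first.

Suppose the balls for the children of $\Delta$ have been built. First add the remaining vertices of $\Delta$, with the planar simplices they span. Add them in order of decreasing distance from $\partial\Delta$, measured along edge paths that avoid the children. The planar part built so far always has connected complement, and hence has $H_1=0$. Next, for each crossing in the piece, cone off the upper side of its star, and route the overstrand through the cone point. Then cone off the upper side and the lower side of the resulting complex with two more vertices. This gives $B_\Delta$. At the very end, cone off the boundary of the root ball.

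Let $h$ record the order in which the vertices were added. A proper sublevel set at a level missing the vertices is a regular neighborhood of the complex built so far. It has $H_1=0$, so its boundary consists of spheres. To define the chambers, cut at a level just after the completion of each generation other than the root. Then the chambers correspond to the pieces, and (2) holds.

Among three consecutive spheres along a path in the tree of chambers, some two come from a parent and its child. By Proposition \ref{disks}(2), there are only two arcs across the region between these two. This implies (3).
\end{proof}

\subsection{A spine of the companion exterior}

\begin{lemma}\label{spine}
After an isotopy in $S^3-K$, the manifold $Y$ is a regular neighborhood of a $2$-complex $\Xi$, made of flat triangles each lying in a tetrahedron of $\mathcal T$, with the following properties.
\begin{enumerate}
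\item $\Xi$ misses the vertices of $\mathcal T$. The vertices of $\Xi$ and $\mathcal T$ have distinct heights and lie in the interiors of chambers. Each vertex of $\Xi$ lies in few triangles.
\item There is a subcomplex $\Xi_0$, with $O(1)$ simplices in each tetrahedron, such that $\Xi-\Xi_0$ is a surface without boundary. Each edge of $\Xi_0$ lies in at most one triangle outside $\Xi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach trees of edges to $K$ to obtain a graph $K^+$ that contains every vertex of $\mathcal T$ and collapses to $K$. Isotope $T$ so that $K^+$ lies in the interior of $V$. The complement of $K^+$ is irreducible and $T$ is incompressible in it. So Haken's normalization procedure (see \cite[Chapter 3]{Mat07}) isotopes $T$ in this complement to a normal surface. We take normal triangles to be flat and normal quadrilaterals to be unions of two flat triangles, with vertices at generic points of the edges of $\mathcal T$.

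In each tetrahedron, $Y$ consists of prisms between parallel normal disks, and at most two \emph{exceptional} blocks. Collapse the prisms along their interval fibers onto their middle disks, keeping the faces and edges that belong to exceptional blocks. Then collapse each exceptional block through one of its faces on $T$. Let $\Xi$ be the result, and let $\Xi_0$ be what remains of the exceptional blocks. Away from $\Xi_0$, the middle disks fit together to form a surface. We may take them to be normal disks of the same form as those of $T$. Each vertex of $\Xi$ lies on an edge of $\mathcal T$, and belongs to $O(1)$ triangles in each of the few tetrahedra around that edge.
\end{proof}

There is no bound on the number of triangles of $\Xi-\Xi_0$ in a chamber. We next show that this surface nevertheless causes few essential changes in the level sets.

A \emph{level graph} is a component of the intersection of $\Xi$ with a level that misses the vertices of $\Xi$ and $\mathcal T$. We regard as its vertices only its points on edges of $\Xi_0$. So it is either a circle missing $\Xi_0$, or a graph with few edges. A \emph{slab} is the part of a chamber between two such levels.

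\begin{lemma}\label{types}
Each chamber can be cut into few slabs so that, in each slab, every component $\Pi$ of $\Xi$ has one of the following types.
\begin{enumerate}
\item[(A)] $\Pi$ is a surface disjoint from $\Xi_0$.
\item[(B)] $\Pi$ contains one vertex of $\Xi$, and the slab contains no other vertex of $\Xi$ or $\mathcal T$.
\item[(C)] $\Pi$ meets $\Xi_0$ but contains none of its vertices, and $\Pi$ is homeomorphic to $G\times[0,1]$ with some open disks removed. Here $G\times\{0\}$ and $G\times\{1\}$ are level graphs, $\Pi\cap\Xi_0$ is vertical, and the removed disks are bounded by level circles that miss $\Xi_0$.
\end{enumerate}
In particular, a chamber contains few components of types (B) and (C).
\end{lemma}

\begin{proof}
First cut the chamber into \emph{thin} slabs, each containing at most one vertex of $\Xi$ or $\mathcal T$. Mark the few thin slabs that contain a vertex of $\Xi_0$ or $\mathcal T$.

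Consider a maximal sequence of consecutive unmarked slabs. In their union, $\Xi_0$ is a product, and the closure of $\Xi-\Xi_0$ is a compact surface. Its boundary consists of level arcs and circles, together with few \emph{sides} along which it is attached to $\Xi_0$. Each side runs monotonically from bottom to top. Let $n$ be the number of sides. Discard the components without sides, and cap off the level boundary circles with abstract disks, to obtain a surface $\Sigma$ with $2n$ corners. Before capping, each component has a double cover that embeds in the torus $T$. Hence $\chi(\Sigma)\geq-n$.

We count with the index $\chi-\frac14\#\{\text{corners}\}$, as in the adjusted Euler characteristic of \cite{Vas25}. The index of $\Sigma$ is at least $-3n/2$. Cut $\Sigma$ along the level arcs, but not the level circles, at the boundaries of all the thin slabs. The index is additive. Each region has an even number of corners, and at least four, because $h$ is constant on level arcs and strictly monotone on sides. A rectangle has index $0$, and any other region with $q$ corners has index at most $-q/12$. So the regions that are not rectangles have at most $18n$ corners in total. Mark also every thin slab that contains a side segment of such a region.

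Now amalgamate consecutive unmarked slabs. This leaves few slabs. In a marked slab, each component either has type (B), or is a product and has type (A) or (C). In an amalgamated slab, the rectangles stack to form rectangles in $\Sigma$ joining the bottom level arcs to the top level arcs. The component of the actual surface in the slab that contains the boundary of such a rectangle is obtained from it by removing disks bounded by level circles. So each component of $\Xi$ in this slab has type (A) or (C).
\end{proof}

\subsection{Models for the slices}\label{models}

Replace $Y$ by a regular neighborhood of $\Xi$ so thin that it meets every slab in a regular neighborhood of the part of $\Xi$ in that slab. Each component $\Pi$ thickens to a \emph{slice} $Z\subset Y$. Adjacent slices meet along planar surfaces $F$, which are thickened level graphs.

The boundary circles of the surfaces $F$ lie on spheres, so they are unknotted. Since $V$ is knotted, each is either trivial in $T$ or a meridian of $V$. Span them by disjoint disks in $V$. This caps off each $F$ to a sphere $\widehat F$. In particular, each $F$ separates $Y$. These spheres cut $S^3$ into regions $\widehat Z$, one for each slice. If some circle is a meridian, the disks cut $V$ into balls, and $\widehat Z$ is obtained from $Z$ by attaching one ball along each component of $Z\cap T$. In that case each component of $Z\cap T$ is planar and has zero or two meridians in its boundary.

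We now describe the slices of each type.

\textbf{Type (A).} Capping the boundary circles of $\Pi$ by disks in the spheres $\widehat F$ gives a closed surface in $S^3$. So $\Pi$ is orientable and $Z=\Pi\times[0,1]$. Two disjoint copies of $\Pi$ lie in $T$, so $\Pi$ is planar.

\textbf{Type (B).} The component of the slab containing $\Pi$ is $S^2\times[0,1]$. We may choose this identification and a disk $\Omega\subset S^2$ so that $\Pi$ is a product outside $\Omega\times[0,1]$ and a cone inside. Thus $\Pi$ is described by three graphs with few edges: one outside $\Omega$, and one in each end of the cylinder. Make each graph polygonal with few segments, by homeomorphisms that agree on $\partial\Omega$, and extend these by taking products and coning. This yields a homeomorphism of $S^3$ taking $Z$ to a polyhedron with few faces in $\R^2\times[0,1]$, with its surfaces $F$ in the two boundary planes.

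\textbf{Type (C).} Let $F$ be the thickening of $G\times\{0\}$. The slice is a product near $\Xi_0$, and the rectangles with holes are two-sided. So $Z$ is homeomorphic to $F\times[0,1]$ with one short tunnel drilled through a thickened rectangle for each removed disk. The components of $Z\cap T$ are planar, and correspond to the circles of $\partial F$. Each has at most two meridians in its boundary, so few tunnels end on meridians. Draw $G$ in the plane with few segments, and embed $Z$ in $\R^2\times[0,1]$ accordingly. We may make the tunnels arbitrarily thin and put them anywhere in their rectangles. If some circle in $T$ is a meridian, this extends to an embedding of $\widehat Z$ in $S^3$, as $S^2\times[0,1]$ with a small ball removed for each tunnel.

We call these embeddings the \emph{models} of the slices of types (B) and (C). We choose them to preserve orientation.

\begin{lemma}\label{no meridian}
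If no boundary circle of any $F$ is a meridian, then $\cross(J)\leq k^{O(1)}$.
\end{lemma}

\begin{proof}
Some component $P$ of some $Z\cap T$ has genus one, so $Z$ has type (B). In the model, subdivide and perturb $P$ so that it still has few faces, and the height has only simple critical points, at distinct levels. Some level circle is then nonseparating in $P$. It is unknotted, so it is a meridian. There is a simple closed curve on $P$ with few segments that crosses this circle once. This curve is isotopic to $J$.
\end{proof}

From now on we assume that there is a meridian.

\begin{lemma}\label{companion diagram}
There is a curve $\ell\subset T$ that crosses each meridional boundary circle of the surfaces $F$ once and misses the trivial ones, and a diagram of $\ell$ with the following properties. Each crossing is between two arcs of $\ell$ that lie in the same slice. The slices in any one chamber account for few crossings.
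\end{lemma}

Note that $\ell$ is isotopic to $J$.

\begin{proof}
In each $F$ with meridional boundary circles, choose a tree consisting of a spanning tree of the level graph (a point, if it is a circle) and one short leg to each meridian. In each component of each $Z\cap T$ with two meridians, join the ends of the two legs by an arc. These arcs form $\ell$. For types (B) and (C), we choose the arcs so that, in the model, they and the trees consist of few segments. Push $\ell$ slightly into $V$, so that it punctures each meridian disk once. Thicken the tree in $F$ to a disk $E_F\subset\widehat F$ with the punctures on its boundary.

A sphere $\widehat F$ that misses $\ell$ bounds a ball that misses $\ell$. Discard all such spheres. The others cut $(S^3,\ell)$ into tangles, each of which is some $\widehat Z$ with balls added. We give each tangle a diagram on a sphere with holes. The holes are the equatorial disks of the complementary balls, and we require each $E_F$ to be the upper hemisphere of its boundary sphere. If $\widehat F$ has two punctures this is no restriction, since $E_F$ is then unique up to isotopy.

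For type (A), the tangle is $S^2\times[0,1]$ with two vertical arcs, and needs no crossings.

For types (B) and (C), use the model. Every $E_F$ with more than two punctures is horizontal. A generic, nearly vertical projection of the arcs and trees has few crossings. Shrink the complementary ball bounded by each $\widehat F$ to a thin lens with $E_F$ as one face. Then shrink $E_F$ within itself to a small round disk, dragging the ends of the arcs along. This replaces each edge of each tree by few parallel strands, so there are still few crossings. If $E_F$ is the lower face of its lens, turn the lens over, at the cost of few crossings.

Finally, glue the diagrams along their holes. Each gluing map matches the punctures and the upper hemispheres, so it is isotopic, relative to the punctures, to the suspension of a map of equators. Hence the result is a diagram of $\ell$. By Lemma \ref{types}, each chamber accounts for few crossings.
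\end{proof}

\subsection{Passages through a shell}

Consider seven consecutive spheres along a path in the tree of chambers. Let $S_0,S_1,S_2,S_3$ be the first, third, fifth and seventh, and let $A\cong S^2\times[0,1]$ be the region between $S_0$ and $S_3$. Call a component of $T\cap A$ \emph{long} if its boundary contains a meridian on $S_0$ and a meridian on $S_3$. For any other component, the part of its oriented boundary on $S_0$ is null-homologous in $T$.

\begin{lemma}\label{long}
Each component of $Y\cap A$ is adjacent to at most two long components. If $|w|\neq1$, there are no long components.
\end{lemma}

\begin{proof}
Since $A$ is simply connected, the graph dual to $T\cap A$ in $A$ is a tree. The long components span a forest in it. It suffices to show that this forest has at most two leaves, and at most one if $|w|\neq1$.

Let $U$ be the closed region of $A$ corresponding to a leaf. The boundary of $U\cap S_0$ is homologous in $T$ to a meridian. As the meridian generates $H_1(Y)$, we must have $U\subset V$, and $U\cap S_0$ generates $H_2(V,\partial V)$. Each $U\cap S_i$ is a planar surface homologous to it. So $K$ has algebraic intersection number $\pm w$ with each $U\cap S_i$, and by nondegeneracy it meets each of them.

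For $i=1,2,3$, let $n_i$ be the number of arcs across the region between $S_{i-1}$ and $S_i$ that lie in $U$. Then $n_i\geq|w|$ and $n_i\equiv w\pmod2$. Follow $K$ in both directions from a point of $U\cap S_1$ until it reaches $S_0\cup S_2$. It stays in $U$, so $n_1+n_2\geq2$. Following it until it reaches $S_0\cup S_3$ gives $n_1+n_3\geq2$. Symmetrically, $n_2+n_3\geq2$. Hence
$$n_1+n_2+n_3\geq3,$$
and the inequality is strict if $|w|\neq1$. By Lemma \ref{sweepout}(3), the sum of $n_1+n_2+n_3$ over all leaves is at most $6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{companion}]
By Lemma \ref{no meridian}, we may assume there is a meridian, and use the diagram of Lemma \ref{companion diagram}. Suppose two interlaced crossings belong to slices $Z,Z'$ whose chambers are at distance at least $7$ in the tree. Then there is a region $A$ as above between these chambers, and $\ell$ contains four disjoint arcs joining $Z$ to $Z'$.

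Since each $F$ separates $Y$, the slices form a tree. The path in it from $Z$ to $Z'$ passes through some component $Z^*$ of $Y\cap A$, entering through a surface $F\subset S_0$ and leaving through a surface $F'\subset S_3$. Each of the four arcs first enters $Z^*$ through $F$ and last leaves it through $F'$. Whenever it leaves $Z^*$ through one of the surfaces, it can return only through the same one. So it contains an arc in $Z^*$ from $S_0$ to $S_3$. Such an arc lies in a long component, and each long component contains only one arc of $\ell$. Thus $Z^*$ is adjacent to four long components, contradicting Lemma \ref{long}.

So interlaced crossings belong to chambers at distance at most $6$. There are few chambers within this distance of a given one, and each accounts for few crossings. This proves $\iota(J)\leq k^{O(1)}$.

If $|w|\neq1$, then by Lemma \ref{long} the curve $\ell$ crosses no region $A$. So it visits few chambers, and the whole diagram has few crossings.
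\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{Rectifiable curves}

\begin{lemma}\label{lattice}
Let $\gamma$ be a rectifiable representative of a nontrivial tame knot $K$, with $\dist(\gamma)\leq D$. Then some satellite of $K$ with nonzero winding number has a polygonal representative of distortion $O(D)$.
\end{lemma}

\begin{proof}
Some homeomorphism of $S^3$ takes a polygon to $\gamma$, and it can be uniformly approximated by piecewise linear homeomorphisms \cite{Moi52}. So $\gamma$ lies, with winding number one, in the interior of a polyhedral solid torus $V$ with core of type $K$.

Consider the closed cubes of the lattice $\epsilon\mathbb Z^3$ that meet $\gamma$, with $\epsilon$ so small that they lie in the interior of $V$. Let $\Lambda$ be the graph formed by their edges. An arc of length $L$ meets $O(1+L/\epsilon)$ cubes, and disjoint lattice edges are at least $\epsilon$ apart. It follows that any $x,y\in\Lambda$ are joined in $\Lambda$ by a path of length $O(D|x-y|)$.

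The curve $\gamma$ is homotopic in $V$ to a closed path in $\Lambda$. Let $\gamma'$ be a shortest closed path in $\Lambda$ with nonzero winding number. It is simple. If two of its points were joined in $\Lambda$ by a path shorter than both arcs of $\gamma'$ between them, we would get two shorter closed paths, one of which has nonzero winding number. So $\gamma'$ is isometrically embedded in $\Lambda$, and $\dist(\gamma')=O(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each crossing of a diagram is interlaced with an even number of others, and a diagram with no interlaced crossings represents the unknot. So $\iota(K)\geq2$, and Proposition \ref{diagram to polygon} gives $\dist_{PL}(K)\leq\iota(K)^{O(1)}$. The middle inequality holds by definition.

For the first inequality, apply Lemma \ref{lattice} with $D=2\dist(K)$ to obtain a satellite $K'$. Proposition \ref{polygon to diagram} gives $\iota(K')\leq D^{O(1)}$, and Proposition \ref{companion} then gives $\iota(K)\leq D^{O(1)}$. Every closed curve has distortion at least $\pi/2$ (see \cite{DS09}), so the factor $2$ can be absorbed in the exponent.
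\end{proof}

\subsection{Satellites and connected sums}

\begin{proof}[Proof of Theorem \ref{satellites}]
The knot $K$ is nontrivial, since its complement contains an incompressible torus. Apply Proposition \ref{companion} with $k=\iota(K)$, and then Theorem \ref{main} to both $K$ and $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
The connected sum is a satellite of each $K_i$ with winding number one, which gives the lower bound. In a connected sum of diagrams, crossings from different summands are not interlaced. So $\iota(K_1\#\cdots\#K_n)\leq\max_i\iota(K_i)$, and Theorem \ref{main} gives the upper bound.
\end{proof}

It remains to check that Theorem \ref{satellites} applies to Whitehead doubles.

\begin{lemma}\label{whitehead}
Every Whitehead double $K\subset V$ of a nontrivial knot is nondegenerate.
\end{lemma}

\begin{proof}
Suppose $K$ misses a connected planar surface with nonzero class in $H_2(V,\partial V)$. Its boundary consists of meridians and trivial circles. Capping them off in a second copy of $V$ gives a nonseparating sphere in the double $S^2\times S^1$ that misses $K$. Its lifts to $S^2\times\R$ separate the lifts of $K$ from one another. But consecutive lifts of the Whitehead curve are clasped, with linking number $\pm1$.
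\end{proof}

\end{document}
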